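\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\II}{{\mathbb I}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Vd}{{\mathcal V}^{d}}
\newcommand{\NL}{{\mathcal N}_{\lambda}}
\newcommand{\HH}{{\rm H}}
\newcommand{\hh}{{\rm h}}
\newcommand{\dv}{{\rm div}}
\newcommand{\rdeg}{\operatorname{rdeg}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}
\title{On Hodge loci of positive density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\addtocounter{section}{-1}

\section{Introduction}

\subsection{Foreword}
By the Noether--Lefschetz theorem, the Hodge classes of a very general
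hypersurface of large degree all come from the ambient variety. Any other
Hodge class survives only on a proper subvariety of the parameter space, its
\emph{Hodge locus}. Green and Voisin determined the largest of these loci for
surfaces in $\PP^3$ (\cite{Gre}, \cite{V1}, \cite{V2}). Otwinowska
(\cite{O1}, \cite{O2}) discovered that in every dimension the size of a Hodge
locus can be enough to prove the Hodge conjecture for the class that defines
it. Her method is infinitesimal and needs a locus of very small codimension.
For fourfolds of degree $d$ in $\PP^5$ it reaches codimensions slightly above
$d^2$, in a parameter space of dimension about $d^5/120$, and $d$ must be large.

This article asks how small the Hodge locus can be allowed to be. Call
\emph{density} of a locus the ratio of its dimension to that of the parameter
space. For fourfolds there is a natural barrier at density $1/32$: every Hodge
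class on a smooth double cover of $\PP^4$ pulls back to a class on a
hypersurface whose Hodge locus has density greater than $1/32$. We come within
a factor two of this barrier.

We show that \emph{a Hodge class on a smooth hypersurface in $\PP^5$, of any
degree, is algebraic as soon as its Hodge locus has density at least $1/2$, and
that any fixed density greater than $1/16$ suffices in large degree}. For
sextic fourfolds, the first case in which the Hodge conjecture for hypersurfaces
in $\PP^5$ is open, this covers every class that imposes at most $241$
conditions on the $426$ moduli.

This follows from a Noether--Lefschetz theorem valid in every dimension
$N\geq 3$: \emph{in a family of hypersurfaces of large degree and of density
greater than $2^{1-N}+\varepsilon$, every monodromy invariant class comes from
the ambient variety, up to a class supported on a divisor}. The threshold is
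exponentially small in $N$, and it is optimal up to an absolute constant. The
proof does not use the Jacobian ring. The cycles are obtained from rational
curves on an auxiliary variety, the total space of the family of hyperplane
sections.

\subsection{Statement of the main theorem}
Varieties are complex, and cohomology has rational coefficients. Let $Y$ be a
smooth connected projective variety of dimension $N+1\geq 4$, embedded by a very
ample line bundle $\OO(1)$. We write $\Vd\subset|\OO_Y(d)|$ for the open set of
smooth hypersurfaces.

\subsubsection{Classes supported on a divisor}\label{coniveau}
For $X$ smooth and projective, let $\HH^k(X)_{\dv}\subset\HH^k(X)$ be the space
of classes that vanish on some dense Zariski open subset. This is the first
step of the coniveau filtration. By \cite[III, 8.2.8]{De} it is the image of
the Gysin map $\HH^{k-2}(\widetilde W)(-1)\to\HH^k(X)$, where $\widetilde W$ is
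a desingularization of a sufficiently large divisor $W\subset X$.

\subsubsection{Families and Hodge loci}\label{families}
A \emph{family of hypersurfaces} is an irreducible variety $Z$ with a
quasi-finite morphism to $\Vd$. For $z\in Z$ we write $j_z\colon X_z\to Y$ for
the corresponding hypersurface. An \emph{invariant class} is a global section
$\lambda=(\lambda_z)$ of the local system on $Z$ with stalks $\HH^N(X_z)$.

Suppose that $N$ is even and that $\lambda\in\HH^N(X)$ is a Hodge class on a
hypersurface $X\in\Vd$. Its Hodge locus $\NL$ is the germ at $X$ of the subset
of $\Vd$ on which the flat transport of $\lambda$ remains a Hodge class. By
\cite[Theorem 1.1]{CDK}, the pairs formed by a hypersurface and an integral
Hodge class of bounded norm make up an algebraic variety which is finite over
$\Vd$. Hence $\lambda$ extends to an invariant class on a family of dimension
$\dim\NL$.

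\subsubsection{Statement}

\begin{theorem}\label{main}
There is a constant $\kappa$, depending only on $Y$ and $\OO(1)$, with the
following property. Let $Z$ be a family of hypersurfaces of degree $d$ such that
$$\dim Z\ \geq\ 2^{1-N}\dim\Vd+\kappa\, d^N .$$
Then for every invariant class $\lambda$ and every $z\in Z$ we have
$$\lambda_z\in j_z^*\HH^N(Y)+\HH^N(X_z)_{\dv}.$$
\end{theorem}

In projective space we gain a factor two, and the bound is explicit in every
degree.

\begin{theorem}\label{proj}
Let $Z$ be a family of hypersurfaces of degree $d$ in $\PP^{N+1}$, with
$N\geq3$, such that
$$\dim Z\ \geq\ \binom{d+N}{N}+
\min\left\{\,2\binom{[d/2]+N+1}{N+1},\ \binom{d}{N+1}+N\right\}.$$
Then $\lambda_z\in\HH^N(X_z)_{\dv}$ for every invariant class $\lambda$ and
every $z\in Z$.
\end{theorem}

As $d\to\infty$ this bound is equivalent to $2^{-N}\dim\Vd$.

\subsubsection{The case $N=4$}

\begin{cor}\label{corY}
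Let $Y$ be a fivefold, let $X\in\Vd$, and let $\lambda\in\HH^4(X)$ be a Hodge
class with $\dim\NL\geq\frac18\dim\Vd+\kappa d^4$. Then $\lambda$ is the sum of
an algebraic class and the restriction of a Hodge class of $Y$.
\end{cor}

\begin{cor}\label{corP}
Let $X\subset\PP^5$ be a smooth hypersurface of degree $d$. A Hodge class
$\lambda\in\HH^4(X)$ is algebraic in each of the following cases:
\begin{enumerate}
\item $\dim\NL\geq\frac12\dim\Vd$, with $d$ arbitrary;
\item $\dim\NL\geq(\frac1{16}+\varepsilon)\dim\Vd$, with $\varepsilon>0$ and
      $d\geq d_0(\varepsilon)$;
\item $d=6$ and $\NL$ has codimension at most $241$.
\end{enumerate}
\end{cor}

\subsubsection{Optimality}\label{optimal}
Let $d=2a$ and let $P(x_1,\dots,x_{N+1})$ define a smooth hypersurface of
degree $d$ in $\PP^N$. Let $R$ be the double cover $y^2+P=0$. Consider the forms
$G(x_0,\dots,x_{N+1})$ of degree $a$ such that $G(1,0,\dots,0)\neq0$ and such
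that the hypersurface
$$X_G=\{G^2+P=0\}\subset\PP^{N+1}$$
is smooth. They form an open set containing $x_0^a$. Since $P$ is irreducible,
$X_G$ determines $G$ up to sign. We thus get a family of dimension
$$\binom{a+N+1}{N+1}>2^{-N-1}\dim\Vd .$$
Setting $y=G$ defines finite surjections $X_G\to R$, and the pullbacks of
classes of $\HH^N(R)$ are invariant. If $a\geq N+1$, then $R$ has a nonzero
holomorphic $N$-form, so these classes are not all supported on a divisor. The
constant $2^{-N}$ in Theorem~\ref{proj} therefore cannot be lowered to
$2^{-N-1}$.

For $N=4$, a Hodge class on $R$ is algebraic if and only if its pullback to
$X_G$ is. So Corollary~\ref{corP}(2) with $1/32$ in place of
$1/16+\varepsilon$ would contain the Hodge conjecture for all smooth double
covers of $\PP^4$ with branch divisor of large degree.

\medskip

Corollaries~\ref{corY} and~\ref{corP} continue the study begun in \cite{O1}
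and \cite{O2}. There the Hodge conjecture is proved in dimension $2n$ for loci
of codimension $O(d^{n+\eta})$, with a small $\eta>0$ depending on $Y$. Loci of
small codimension have since been studied further, for instance in \cite{Vi}
and \cite{Kl}. For $d\leq5$, Corollary~\ref{corP} holds with no condition on the
locus, by \cite{Zu} and \cite{CM}. For $d\geq6$, the other results we know
concern either special equations (\cite{Sh}, \cite{PV}) or deformations of a
cycle that is already given (see \cite{BKP} for Calabi--Yau fourfolds).

\subsection{Structure of the proof}

\subsubsection{Descent to the hyperplane sections}
We cut all members of the family by one Lefschetz pencil. The sections depend on
only $O(d^N)$ parameters, so a large family has large subfamilies along which a
given section does not move. We show that, away from a divisor, an invariant
class comes from the total space of the family of sections. For a Hodge class on
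a fourfold, this reflects the fact that its normal function is constant along
those subfamilies. The class then descends further, to the maximal rationally
connected quotient $R$ of that total space. The variety $R$ is not uniruled
(Proposition~\ref{descent}).

The first step adapts Griffiths' argument on the intermediate Jacobian of a
general hyperplane section \cite{Gri}. Voisin \cite{V4} also compares Hodge
levels along the fibres of a classifying map. The second step is the argument of
Bloch and Srinivas \cite{BS}, in the relative form used by Arapura \cite{Ar}.

\subsubsection{Local study of the maps to $R$}
Each $X_z$ now has a rational map to $R$. If this map extends to $Y$, the
theorem follows. Otherwise we bound $\dim Z$ by counting sections of the normal
bundle $V$ of its graph in $Y\times R$. The Miyaoka--Mori criterion bounds the
degree of $V$ by that of $\OO(d)$ (Proposition~\ref{normal}). If no line
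subbundle takes more than about half of this degree, an estimate in the style of
Castelnuovo gives the required bound (Proposition~\ref{sections}).

If there is such a line subbundle, we use it to construct a generically finite
cover of $Y$ to which the map extends. The Hodge index theorem then gives the
same bound, unless the cover has degree one (Proposition~\ref{rankone}).

\subsubsection{Remark}
Unlike the theorem of \cite{O2}, our results give no bound on the degrees of the
cycles, and they do not treat the local Hodge loci of arbitrary complex classes.
In dimension $N>4$ they give the first step of the coniveau filtration and do
not give algebraicity. We leave open the exact threshold in projective space,
which lies between $2^{-N-1}$ and $2^{-N}$.

\section{A non-uniruled variety attached to a family}\label{secR}

Nothing in this section is specific to hypersurfaces.

\subsection{Notation and recollections}\label{setup}
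A point of an irreducible variety is called \emph{general} if it is generic over
a countable field of definition of the data at hand. A general point of the
source of a rational map is a smooth and general point of the component of the
fibre that contains it. The tangent space to that fibre is the kernel of the
differential.

Let $Z$ be an irreducible variety, and let $\X\subset Z\times\PP^M$ be a smooth
projective family with connected fibres $X_z$ of dimension $N\geq3$. Invariant
classes are defined as in Section~\ref{families}. The following fact is well
known.

\begin{lemma}\label{special}
Let $\lambda$ be an invariant class. The set of $z\in Z$ such that
$\lambda_z\in\HH^N(X_z)_{\dv}$ is a countable union of closed subvarieties.
\end{lemma}

\begin{proof}
The pairs $(z,W)$, with $W\subset X_z$ an effective divisor, are parametrized by
countably many schemes projective over $Z$. Each is a finite union of
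irreducible strata over which the pair $(X_z,W)$ is topologically locally
trivial. Suppose that $\lambda_z$ vanishes on $X_z\setminus W$ at one point of a
stratum $S$. It then does so at all points of $S$. It is enough to prove the
same at each point of $\overline S$.

Take a small disc $\Delta\to\overline S$ centred at such a point, with
$\Delta\setminus0$ mapping to $S$. Let $W_\Delta\subset\X_\Delta$ be the induced
family of divisors. The Poincar\'e dual of $\lambda$ in
$\HH_N(\X_\Delta)=\HH_N(X_0)$ comes from $\HH_N(W_s)$ for $s\neq0$. Hence it
comes from $\HH_N(W_\Delta)=\HH_N(W_0)$.
\end{proof}

From now on we shrink $Z$ so that it is smooth, and we assume
\begin{equation}\label{adjoint}
\HH^0(X_z,K_{X_z}(1))\neq0 .
\end{equation}
We fix a pencil of hyperplanes $(H_t)$, with affine parameter $t\in\Aff^1$,
which cuts out a Lefschetz pencil on the general $X_z$. For $b=(z,t)$ put
$D_b=X_z\cap H_t$. For general $b$, let $Z_b$ be the irreducible component
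through $z$ of
$$\{\,z'\in Z\ |\ X_{z'}\cap H_t=D_b\,\}.$$

\subsection{Statement}
The proof of the next proposition occupies Section~\ref{proofdescent}.

\begin{prop}\label{descent}
There are a smooth projective variety $R$ which is not uniruled (possibly a
point) and a dominant rational map $\rho\colon\X\dashrightarrow R$, with the
following properties for general $b=(z,t)$.
\begin{enumerate}
\item For every invariant class $\lambda$ there is a class $\mu\in\HH^N(R)$ such
that $\lambda_z=\rho_z^*\mu$ on a dense open subset of $X_z$. Here
$\rho_z=\rho|_{X_z}$.
\item For general $p\in D_b$, the map $\rho$ is defined at $(z,p)$, and
$z'\mapsto\rho(z',p)$ is constant on $Z_b$.
\end{enumerate}
\end{prop}

If $\rho_z$ is not generically finite onto its image, then on a dense open
subset it factors through an affine variety of dimension less than $N$. In that
case $\lambda_z\in\HH^N(X_z)_{\dv}$.

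\subsection{The canonical class of $R$}\label{canonical}
Fix a general $b=(z,t)$, and put $X=X_z$ and $T=T_zZ_b$. We denote by $X^\circ$
an open subset of $X$ whose complement has codimension at least two and along
which $\rho$ is a morphism. We allow ourselves to remove further subsets of
codimension two from $X^\circ$. This does not change the sections of vector
bundles.

Let $C$ be the intersection of $X$ with $N-1$ general hyperplanes. It is a
smooth irreducible curve contained in $X^\circ$. We have
\begin{equation}\label{MM}
\deg\,(\rho^*K_R)|_C\ \geq\ 0 .
\end{equation}
Indeed, otherwise a curve of negative canonical degree would pass through a
general point of $R$, and $R$ would be uniruled by \cite[Theorem 1]{MM}.

Here is a first application. It is not needed later.

\begin{cor}\label{CY}
Suppose that the $X_z$ have trivial canonical bundle, and that the
Kodaira--Spencer map $T\to\HH^1(X,T_X)$ is nonzero. Then every invariant class
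is supported on a divisor in every fibre. If $N=4$, every invariant Hodge class
is algebraic.
\end{cor}

\begin{proof}
Condition~\eqref{adjoint} holds. Suppose that $\rho_z$ is generically finite
onto its image, and put $\mathcal E=\rho_z^*T_R/T_X$ on $X^\circ$. Every
$v\in T_zZ$ defines a section of $\mathcal E$. These sections generate
$\mathcal E$ generically, because $\rho$ is dominant. By~\eqref{MM} we have
$\deg\mathcal E|_C\leq0$, so $\mathcal E|_C$ is a trivial vector bundle. We may
therefore assume that $T_X$ is a subbundle of $\rho_z^*T_R$ on $X^\circ$.

For $v\in T$ the section vanishes on $D_b$, by Proposition~\ref{descent}(2).
Hence it vanishes on $C$, and so it is zero. Thus $v$ has a unique lift to a
section of $\ker d\rho$ on $X^\circ$. This lift extends to a section of
$T_\X|_X$, so the Kodaira--Spencer class of $v$ is zero. This contradicts the
hypothesis.

Hence $\rho_z$ is not generically finite, and Lemma~\ref{special} gives the
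first assertion. The second follows from the Lefschetz theorem on
$(1,1)$-classes, as in Section~\ref{proofcor}.
\end{proof}

\section{Local description of the maps to $R$}\label{seclocal}

We return to a family $Z$ of hypersurfaces in $Y$ satisfying~\eqref{adjoint},
and we keep the notation of Section~\ref{canonical}. As $z$ is general, the map
$Z\to\Vd$ is an immersion at $z$, so
$$T\subset T_zZ\subset\HH^0(X,\OO_X(d)).$$
Let $\delta$ be the degree of $Y$. The curve $C$ has degree $d\delta$. It is a
divisor in $|\OO_\Sigma(d)|$, where $\Sigma$ is a general linear section of $Y$
of dimension two. For a coherent sheaf $E$ on $C$ we define the \emph{reduced
degree}
$$\rdeg E=\frac{\deg E}{d\delta},$$
so that $\rdeg\OO_C(1)=1$. For a vector bundle $E$ on $X^\circ$ we write $E_C$
for its restriction to $C$, and $\hh^0(E)$ for $\hh^0(X^\circ,E)$.

\subsection{The normal bundle of the graph}
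Let $V$ be the normal bundle of the graph of $\rho_z\colon X^\circ\to R$ in
$Y\times R$. Thus $V=(T_Y\oplus\rho_z^*T_R)/T_X$, and there is an exact sequence
$$0\to\rho_z^*T_R\to V\to\OO_{X^\circ}(d)\to0 .$$
A vector $v\in T_zZ$ moves the graph and defines a section $s_v$ of $V$.
Explicitly, $s_v(p)$ is the class of $(w,d\rho(v,w))$ for any $w\in T_pY$ such
that $(v,w)$ is tangent to $\X\subset Z\times Y$. In particular
\begin{equation}\label{zero}
s_v(p)=0\quad\Longleftrightarrow\quad
(v,0)\in T_{(z,p)}\X\ \text{ and }\ d\rho(v,0)=0 .
\end{equation}
Up to sign, the image of $s_v$ in $\HH^0(\OO_X(d))$ is $v$.

Choose an integer $c_0\geq0$ such that $T_Y(c_0)$ is globally generated, and put
$c=(N+1)c_0$. For $Y=\PP^{N+1}$ we take $c=0$.

\begin{prop}\label{normal}
\begin{enumerate}
\item The map $v\mapsto s_v$ embeds $T$ in $\HH^0(V(-D_b))\simeq\HH^0(V(-1))$.
\item Every subsheaf of $V_C$ has reduced degree at most $d+c$.
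\item If $Y=\PP^{N+1}$, then $V$ is generically generated by its global
sections, and $\det V=\OO(e)$ with $e\leq d$.
\end{enumerate}
\end{prop}

\begin{proof}
Assertion 1 follows from~\eqref{zero} and Proposition~\ref{descent}(2).

By~\eqref{MM} we have $\rdeg V_C\leq d$. Since $\rho$ is dominant, $V$ is
generically generated by the image of $T_Y$ together with the sections $s_v$,
$v\in T_zZ$. So every quotient of $V_C$ contains a subsheaf of the same rank of
the form $\OO^{\oplus i}\oplus\OO(-c_0)^{\oplus j}$, with $j\leq N+1$. Every
quotient therefore has reduced degree at least $-c$. This gives assertion 2.

In projective space $T_Y$ is globally generated, and
${\rm Pic}\,X^\circ={\rm Pic}\,X$ is generated by $\OO(1)$ because $N\geq3$.
This gives assertion 3.
\end{proof}

\subsection{Sections of vector bundles of bounded degree}
For a real number $w\geq0$ put
$$\beta(w)=\sum_{1\leq k\leq w}\binom{k+N-2}{N-1}\bigl(1+2\delta(w-k)\bigr).$$
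This function is nondecreasing, and
$\beta(w)=2\delta\,\frac{w^{N+1}}{(N+1)!}+O(w^N)$. The next proposition is proved
in Section~\ref{proofsections}.

\begin{prop}\label{sections}
Let $E$ be a vector bundle on $X^\circ$.
\begin{enumerate}
\item If every subsheaf of $E_C$ has reduced degree at most $w$, then
$\hh^0(E(-1))\leq\beta(w)$.
\item If every subsheaf of $E_C$ has reduced degree at most $2w$, and every
subsheaf of rank one has reduced degree at most $w$, then
$\hh^0(E(-1))\leq2\beta(w)$.
\end{enumerate}
Suppose now that $Y=\PP^{N+1}$, that $E$ is generically generated by its global
sections, and that $\det E=\OO(e)$ with $e\leq d$.
\begin{enumerate}
\setcounter{enumi}{2}
\item If every subsheaf of rank one of $E_C$ has reduced degree at most
$(d+1)/2$, then $\hh^0(E(-1))\leq2\binom{[d/2]+N+1}{N+1}$.
\item If the sections of $E(-1)$ generate a subsheaf of rank at least $r\geq1$,
then $\hh^0(E(-1))\leq r-1+\binom{e-r+N+1}{N+1}$.
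\end{enumerate}
\end{prop}

\subsection{Line subbundles of large degree}
We say that $\rho_z$ \emph{extends to $Y$} if it is the restriction of a
rational map $Y\dashrightarrow R$. The next proposition is proved in
Section~\ref{proofrankone}.

\begin{prop}\label{rankone}
Suppose that $V_C$ has a subsheaf of rank one and of reduced degree greater than
$(d+c+1)/2$.
\begin{enumerate}
\item There is an exact sequence of vector bundles $0\to L\to V\to Q\to0$ on
$X^\circ$, with $L$ of rank one, such that every subsheaf of $Q_C$ has reduced
degree less than $(d+c-1)/2$.
\item Put $q=\hh^0(Q(-1))$. Suppose that $\rho_z$ does not extend to $Y$ and
that $\dim T>2q+d^2\delta+1$. Then there is a line bundle $A$ on $X$ such that
$$\rdeg A_C\leq d/2\qquad\text{and}\qquad\dim T\leq q+\hh^0(A).$$
\end{enumerate}
\end{prop}

\section{Proof of the theorems}

\subsection{Reduction to a bound on $T$}\label{reduction}
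By Lemma~\ref{special} and the countability of $\HH^N(Y)$, it is enough to prove
the theorems for general $z$. The divisors $X_{z'}\cap H_t$ all belong to the
linear system $|\OO_{Y\cap H_t}(d)|$, so
\begin{equation}\label{fibre}
\dim T\ \geq\ \dim Z-\hh^0(Y\cap H_t,\OO(d))+1 .
\end{equation}

Suppose that $\rho_z$ is the restriction of $\sigma\colon Y\dashrightarrow R$.
Let $\mu$ be as in Proposition~\ref{descent}(1). The graph of $\sigma$, acting as
a correspondence, sends $\mu$ to a class $\alpha\in\HH^N(Y)$ which equals
$\sigma^*\mu$ on the domain of $\sigma$. Then $\lambda_z-j_z^*\alpha$ vanishes on
a dense open subset of $X$. This is the conclusion of Theorem~\ref{main}. It
also gives that of Theorem~\ref{proj}, because the classes of
$\HH^N(\PP^{N+1})$ are supported on a hyperplane.

We may therefore assume that $\rho_z$ does not extend to $Y$, and we have to
bound $\dim T$.

\subsection{Proof of Theorem~\ref{main}}
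Condition~\eqref{adjoint} holds for large $d$. For the remaining degrees we make
the hypothesis of the theorem empty by enlarging $\kappa$. Put $w=(d+c+1)/2$.

If every rank one subsheaf of $V_C$ has reduced degree at most $w$, then
$\dim T\leq2\beta(w)$ by Propositions~\ref{normal} and~\ref{sections}(2).

Otherwise Proposition~\ref{rankone} applies. Proposition~\ref{sections}(1),
used for $Q$ and for $A(1)$, gives $q\leq\beta(w)$ and
$\hh^0(A)\leq\beta(w+1)$.

In all cases we obtain
$$\dim T\leq2\beta(w+1)+d^2\delta+1
=2^{1-N}\,\delta\,\frac{d^{N+1}}{(N+1)!}+O(d^N).$$
Now $\dim\Vd=\delta\,d^{N+1}/(N+1)!+O(d^N)$ and
$\hh^0(Y\cap H_t,\OO(d))=O(d^N)$. The implied constants depend only on $Y$ and
$\OO(1)$. For $\kappa$ large enough this contradicts~\eqref{fibre}. \qed

\subsection{Proof of Theorem~\ref{proj}}
If $d\leq N+1$, then $X$ is Fano, hence rationally connected (\cite{Ca},
\cite{KMM}). Lemma~\ref{BS} below, with $R$ a point, then gives the result. So
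assume $d\geq N+2$. Condition~\eqref{adjoint} holds. Put $a=[d/2]$.
By~\eqref{fibre},
$$\dim T>\binom{d}{N+1}+N\qquad\text{or}\qquad\dim T>2\binom{a+N+1}{N+1}.$$

Suppose that the first inequality holds. If $\rho_z$ were generically finite onto
its image, the map $T_Y|_{X^\circ}\to V$ would be injective. Since $T_Y(-1)$ is
globally generated, Proposition~\ref{sections}(4) with $r=N+1$ would give
$\dim T\leq N+\binom{d}{N+1}$. So $\rho_z$ is not generically finite, and
$\lambda_z\in\HH^N(X)_{\dv}$.

It remains to exclude the second inequality. If $V_C$ has no rank one subsheaf of
reduced degree greater than $(d+1)/2$, it is excluded by
Proposition~\ref{sections}(3). Otherwise we apply Proposition~\ref{rankone}. The
bundle $Q$ is generically generated by its sections, and $\det Q=\OO(e)$ with
$e<(d-1)/2$, that is $e\leq a-1$. Proposition~\ref{sections}(4) gives
$q\leq\binom{a+N-1}{N+1}$. A line bundle $A$ with $\rdeg A_C\leq d/2$ is
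$\OO(k)$ for some $k\leq a$, so
$$q+\hh^0(A)\leq2\binom{a+N+1}{N+1}.$$
Finally
\begin{align*}
\binom{a+N+1}{N+1}-q&\geq\binom{a+N}{N}+\binom{a+N-1}{N}
 \geq\binom{a+3}{3}+\binom{a+2}{3}\\
&=\sum_{i=1}^{a+1}i^2\geq a^2+(a+1)^2\geq\frac{d^2+1}{2},
\end{align*}
so $2q+d^2+1\leq2\binom{a+N+1}{N+1}$ as well. The second inequality therefore
contradicts Proposition~\ref{rankone}(2). \qed

\subsection{Proof of Corollaries~\ref{corY} and~\ref{corP}}\label{proofcor}
Extend $\lambda$ to an invariant class on a family of dimension $\dim\NL$. By
Theorem~\ref{main} and Section~\ref{coniveau}, $\lambda$ lies in the image of a
morphism of polarizable Hodge structures
$$\HH^4(Y)\oplus\HH^2(\widetilde W)(-1)\to\HH^4(X).$$
By semisimplicity, $\lambda$ is the image of a Hodge class. The Hodge classes in
$\HH^2(\widetilde W)$ are algebraic by the Lefschetz theorem on $(1,1)$-classes.
This proves Corollary~\ref{corY}.

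For Corollary~\ref{corP} we argue in the same way with Theorem~\ref{proj}, and we
only have to evaluate its bound. Divided by $\binom{d+5}{5}$, the bound is at most
$$\frac{5}{d+5}+2\prod_{i=1}^5\frac{d/2+i}{d+i}.$$
This expression decreases to $1/16$, and it is less than $0.45$ for $d=12$. This
gives assertion 2, and assertion 1 for $d\geq12$. For $d\leq5$ we saw that no
hypothesis is needed. The remaining cases, and assertion 3, are read from the
following table.
$$\begin{array}{c|cccccc}
d&6&7&8&9&10&11\\ \hline
\dim\Vd&461&791&1286&2001&3002&4367\\
\text{bound of Theorem~\ref{proj}}&220&355&555&845&1257&1831
\end{array}$$
\qed

\section{Proof of Proposition~\ref{descent}}\label{proofdescent}

\subsection{The family of hyperplane sections}
Let $B\subset Z\times\Aff^1$ be a dense open set over which the $D_b$ are smooth,
and let $g\colon\D\to B$ be their family. The projection $\D\to\X$ is birational.

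Consider the map $b=(z,t)\mapsto(t,[D_b])$ from $B$ to
$\Aff^1\times{\rm Hilb}(\PP^M)$. Let $B'$ be a smooth variety whose function field
is the algebraic closure in $\CC(B)$ of the function field of the image. After
shrinking $B$ and $B'$ we have a cartesian square
$$\begin{array}{ccc}
\D&\stackrel{\pi}{\longrightarrow}&\D'\\
{\scriptstyle g}\downarrow\ \ &&\ \ \downarrow{\scriptstyle g'}\\
B&\stackrel{\psi}{\longrightarrow}&B'
\end{array}$$
in which $g'$ is smooth and projective, and $\psi$ is smooth, surjective and
topologically locally trivial, with connected fibres. The fibre $\Phi$ of $\psi$
through a general $b=(z,t)$ is a dense open subset of $Z_b\times\{t\}$, and
$g^{-1}(\Phi)=\Phi\times D_b$.

By the Lefschetz theorems we have
$$R^{N-1}g_*\QQ=\II\oplus\VV ,$$
where $\II_b=\HH^{N-1}(X_z)$ and $\VV_b$ is the vanishing cohomology of
$D_b\subset X_z$. Since $\pi_1(B)\to\pi_1(B')$ is onto, this decomposition comes
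from a decomposition of $R^{N-1}g'_*\QQ$. We use the same letters for its
summands. We need two properties of $\VV$.

First, $\VV\otimes\CC$ is irreducible. This is already so along one Lefschetz
pencil, by the Picard--Lefschetz formula and the conjugacy of the vanishing
cycles \cite[II, \S3.2.3]{V3}.

Second, the Hodge types $(N-1,0)$ and $(0,N-1)$ occur in $\VV_b$. Indeed, a
nonzero section of $K_{X_z}(1)$ exists by~\eqref{adjoint}. Its residue along a
general member of the pencil is a nonzero holomorphic form in the vanishing
cohomology.

\subsection{Descent to $\D'$}
Let $\overline\X$ be a smooth projective compactification of $\X$, and put
$K=\HH^N(\overline\X)$.

\begin{lemma}\label{kunneth}
For every $\Lambda\in K$, the pullback of $\Lambda$ to $\Phi\times D_b$ has zero
K\"unneth component in $\HH^1(\Phi)\otimes\VV_b$.
\end{lemma}

\begin{proof}
Taking this component defines a morphism of mixed Hodge structures
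$K\to\HH^1(\Phi)\otimes\VV_b$. Let $K_0$ be its kernel. As $\Phi$ varies, these
maps form a morphism of local systems on $B'$,
$$\theta\colon K\otimes\VV^\vee\to R^1\psi_*\QQ .$$
Since $\VV$ is absolutely irreducible, every local subsystem of
$K\otimes\VV^\vee$ has the form $K'\otimes\VV^\vee$ for a subspace $K'\subset K$.
Hence $\ker\theta=K_0\otimes\VV^\vee$, and we get an injective morphism of mixed
Hodge structures
$$(K/K_0)\otimes\VV_b^\vee\hookrightarrow\HH^1(\Phi).$$
If $K\neq K_0$, the source contains two Hodge types whose first indices differ by
$N-1\geq2$. But the only types in the first cohomology of a smooth variety are
$(1,0)$, $(0,1)$ and $(1,1)$. So $K=K_0$.
\end{proof}

For general $z$, let $U_z=B\cap(\{z\}\times\Aff^1)$ and $\D_z=g^{-1}(U_z)$. The
map $\D_z\to X_z$ is birational. Let $\overline{\D'}$ be a smooth projective
compactification of $\D'$.

\begin{lemma}\label{toD}
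For every invariant class $\lambda$, the pullback of $\lambda_z$ to $\D_z$ lies
in the image of $\pi^*\colon\HH^N(\overline{\D'})\to\HH^N(\D_z)$.
\end{lemma}

\begin{proof}
By \cite[II, 4.1.1]{De}, the class $\lambda$ is induced by some $\Lambda\in K$,
and the Leray spectral sequences of $g$ and $g'$ degenerate at $E_2$. Write
$L^\bullet$ for the Leray filtrations.

We have $\HH^0(B,R^Ng_*\QQ)=\HH^0(B',R^Ng'_*\QQ)$. So there is a class
$\Lambda_0\in\HH^N(\D')$ such that $\Lambda-\pi^*\Lambda_0\in L^1\HH^N(\D)$. Let
$\xi\in\HH^1(B,\VV)$ be the $\VV$-component of its image in
$$L^1/L^2=\HH^1(B,\II)\oplus\HH^1(B,\VV).$$
On $\Phi\times D_b$ the class $\pi^*\Lambda_0$ is pulled back from $D_b$. Hence
the restriction of $\xi$ to $\Phi$ is the K\"unneth component of $\Lambda$
considered in Lemma~\ref{kunneth}, and it is zero. The exact sequence
$$0\to\HH^1(B',\VV)\to\HH^1(B,\VV)\to\HH^0(B',R^1\psi_*\QQ\otimes\VV)$$
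shows that $\xi$ comes from $B'$. Lift the corresponding class of
$\HH^1(B',\VV)$ to $\Lambda_1\in L^1\HH^N(\D')$. Then
$\Lambda-\pi^*(\Lambda_0+\Lambda_1)$ lies in $L^1$, and its image in $L^1/L^2$
lies in $\HH^1(B,\II)$.

Now restrict to $\D_z$. Since $U_z$ is an affine curve, $L^2\HH^N(\D_z)=0$.
Moreover $\II$ is constant on $U_z$. So the pullback of $\lambda_z$ lies in the
image of the morphism of mixed Hodge structures
$$\HH^N(\D')\ \oplus\ \bigl(\HH^1(U_z)\otimes\HH^{N-1}(X_z)\bigr)\to\HH^N(\D_z)$$
given by $\pi^*$ and the cup product. This pullback belongs to $W_N$. By
strictness, it is the image of an element of $W_N$. The second summand is pure of
weight $N+1$, because $U_z$ is an open subset of the line. Finally
$W_N\HH^N(\D')$ is the image of $\HH^N(\overline{\D'})$, by
\cite[II, 3.2.17]{De}.
\end{proof}

\subsection{The maximal rationally connected quotient}

\begin{lemma}\label{BS}
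Let $f\colon S\to R$ be a surjective morphism of smooth connected projective
varieties whose general fibre is rationally connected. Then there is a divisor
$W\subset S$ such that every class in $\HH^k(S)$ agrees on $S\setminus W$ with a
class of $f^*\HH^k(R)$.
\end{lemma}

\begin{proof}
Let $i\colon R_1\to S$ be a desingularization of a multisection, so that
$f_1=f\circ i$ is generically finite of some degree $\nu$. Let $\Gamma$ be the
self-correspondence of $S$ which acts on cycles as
${\rm id}-\frac1\nu\,i_*f_1^*f_*$. It sends a general point of $S$ to a zero-cycle
of degree zero on a rationally connected fibre, hence to zero in
${\rm CH}_0(S)_\QQ$. By \cite{BS} (see \cite[II, Theorem 10.19]{V3}), $\Gamma$ is
rationally equivalent to a cycle supported on $W\times S$ for some divisor $W$.
Therefore
$$\Gamma^*\alpha=\alpha-\tfrac1\nu f^*f_{1*}i^*\alpha$$
vanishes on $S\setminus W$ for every $\alpha\in\HH^k(S)$.
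\end{proof}

\noindent
{\bf End of the proof of Proposition~\ref{descent}.}
Let $\overline{\D'}\dashrightarrow R$ be the maximal rationally connected quotient
(\cite{Ca}, \cite{KMM}), with $R$ smooth and projective. By
\cite[Corollary 1.4]{GHS}, $R$ is not uniruled. Let $\rho$ be the composite
$$\X\dashrightarrow\D\stackrel{\pi}{\longrightarrow}\D'\dashrightarrow R .$$
Assertion 2 holds because $\pi$ contracts $\Phi\times\{p\}$. For assertion 1,
apply Lemma~\ref{BS} to a resolution $S\to R$ of
$\overline{\D'}\dashrightarrow R$. For general $z$, the image of $X_z$ in $S$ is
not contained in $W$. Lemma~\ref{toD} now gives the result. \qed

\section{Proof of Proposition~\ref{sections}}\label{proofsections}

\subsection{Reduction to the curve $C$}
For a vector bundle $F$ on $C$ put
$$m(F)=\hh^0(C,F)-\hh^0(C,F(-1)).$$
Let $X=X_0\supset X_1\supset\dots\supset X_{N-1}=C$ be the successive general
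hyperplane sections, and put $X_i^\circ=X_i\cap X^\circ$. Filtering sections by
their order of vanishing along $X_{i+1}$ gives
$$\hh^0(X_i^\circ,E)\leq\sum_{k\geq0}\hh^0(X_{i+1}^\circ,E(-k)).$$
Also $\hh^0(C,F)=\sum_{k\geq0}m(F(-k))$. Combining these $N$ relations, we obtain
\begin{equation}\label{flag}
\hh^0(E(-1))\ \leq\ \sum_{k\geq1}\binom{k+N-2}{N-1}\,m(E_C(-k)).
\end{equation}

\subsection{Uniform position}
The two lemmas of this section extend Castelnuovo's method
\cite[Chapter III]{ACGH} to vector bundles. For semistable bundles on plane
curves, related bounds are obtained in \cite{FL} by means of stability
conditions.

Let $\Gamma$ be a general hyperplane section of $C$. It consists of $n=d\delta$
points, which the monodromy permutes by the full symmetric group
\cite[III, \S1]{ACGH}. Let $F$ be a globally generated bundle of rank $r$ on $C$.
By semicontinuity and monodromy, for $\Gamma'\subset\Gamma$ the number
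$\hh^0(F(-\Gamma'))$ depends only on the cardinality of $\Gamma'$.

Let $\Gamma'$ have $j$ points, with $0\leq j\leq n-1$, and let
$p\in\Gamma\setminus\Gamma'$. The values at $p$ of the sections vanishing on
$\Gamma'$ form a space whose dimension $r_j$ depends only on $j$. We have
$r=r_0\geq r_1\geq\dots\geq r_{n-1}$ and $m(F)=\sum_jr_j$. For $1\leq i\leq r$ put
$j_i(F)=\max\{j\ |\ r_j\geq i\}$. Then
\begin{equation}\label{mj}
m(F)=r+\sum_{i=1}^rj_i(F).
\end{equation}

\begin{lemma}\label{castelnuovo}
We have $m(F)\leq r+2\delta\rdeg F$.
\end{lemma}

\begin{proof}
Write $j_i=j_i(F)$, and put $u_s=j_1(\OO_C(s))=m(\OO_C(s))-1$ for $s\geq0$.
Multiplying sections of $F$ by sections of $\OO_C(s)$ shows that
$$j_i(F(s))\geq\min(n-1,\ j_i+u_s).$$
For $x,y\in[0,n-1]$ we have $\min(x,y)\geq xy/(n-1)$. So~\eqref{mj} gives
$$m(F(s))-r\,m(\OO_C(s))\ \geq\ \sum_i\min(n-1-u_s,\ j_i)
\ \geq\ \frac{n-1-u_s}{n-1}\sum_ij_i .$$
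Sum these inequalities over $0\leq s\leq s_0$, with $s_0$ large. The sum of the
left-hand sides is at most $\hh^0(F(s_0))-r\,\hh^0(\OO_C(s_0))$, which equals
$\deg F$ by Riemann--Roch. The right-hand sides are all nonnegative.

For $s<d$ we have $\HH^1(\Sigma,\OO(s-d))=0$ by Kodaira vanishing, so the
sections of $\OO_C(s)$ extend to $\Sigma$. Their restriction to $\Gamma$ then
factors through a hyperplane section of $\Sigma$, which is a smooth irreducible
curve of degree $\delta$. Hence $u_s\leq\delta s$ for $s<d$. Since
$\delta(d-1)\leq n-1$, we get
$$\deg F\ \geq\ \sum_{s=0}^{d-1}\Bigl(1-\frac{\delta s}{n-1}\Bigr)\sum_ij_i
\ \geq\ \frac d2\sum_ij_i .$$
The lemma now follows from~\eqref{mj}.
\end{proof}

\begin{lemma}\label{determinant}
Suppose that $C$ is a plane curve and that $\det F$ embeds in $\OO_C(s)$, with
$s\leq d-2$. Then $m(F)\leq r+s$.
\end{lemma}

\begin{proof}
Otherwise $\sum_ij_i(F)\geq s+1$. Since $s+2\leq d$, we can choose a point
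$p\in\Gamma$ and disjoint subsets $\Gamma_1,\dots,\Gamma_r$ of $\Gamma\setminus p$
such that $|\Gamma_i|\leq j_i(F)$ and $\sum_i|\Gamma_i|=s+1$. The values at $p$ of
the sections vanishing on $\Gamma_i$ form a space of dimension at least $i$. We
can therefore choose successively sections $\sigma_1,\dots,\sigma_r$, with
$\sigma_i$ vanishing on $\Gamma_i$, whose values at $p$ are independent.

As $\Gamma$ is general, the embedding $\det F\to\OO_C(s)$ is an isomorphism at
$p$. The image of $\sigma_1\wedge\dots\wedge\sigma_r$ is thus a form of degree $s$
on the plane which vanishes at $s+1$ points of a line and does not vanish at the
point $p$ of that line. This is impossible.
\end{proof}

\subsection{End of the proof}
For $k\geq1$, let $F_k\subset E_C(-k)$ be the subsheaf generated by the global
sections, and let $r$ be its rank. It is a subbundle at the points of the general
section $\Gamma$, so $m(E_C(-k))=m(F_k)$. This number is zero if $r=0$, and we
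assume $r\geq1$. Note that $\deg F_k\geq0$.

\subsubsection{Assertion 1}
We have $0\leq\rdeg F_k\leq w-rk$. So $k\leq w$, and Lemma~\ref{castelnuovo} gives
$$m(F_k)\leq r+2\delta(w-rk)\leq1+2\delta(w-k).$$
We conclude by~\eqref{flag}.

\subsubsection{Assertion 2}
If $r=1$, the preceding bounds hold. If $r\geq2$, we have
$0\leq\rdeg F_k\leq2w-rk$. So $k\leq w$, and
$$m(F_k)\leq r+2\delta(2w-rk)\leq2\bigl(1+2\delta(w-k)\bigr).$$
We conclude again by~\eqref{flag}.

\subsubsection{Assertion 3}
If $r=1$, then $\rdeg F_k\leq(d+1)/2-k$, and Lemma~\ref{castelnuovo} gives
$m(F_k)\leq d+2-2k$. Suppose $r\geq2$. Taking the exterior product with $\rk E-r$
general sections of $E$ embeds $\det F_k$ in $\OO_C(e-rk)$, and $e-rk\leq d-2$.
Lemma~\ref{determinant} gives
$$m(F_k)\leq r+e-rk\leq d+2-2k .$$
Put $a=[d/2]$. In both cases $m(F_k)\leq2(a+2-k)$, so~\eqref{flag} yields
$$\hh^0(E(-1))\leq2\sum_{i=0}^{a}\binom{i+N-1}{N-1}(a+1-i)=2\binom{a+N+1}{N+1}.$$

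\subsubsection{Assertion 4}
Here we work on $X^\circ$. Let $E'\subset E(-1)$ be the subsheaf generated by the
global sections, and let $r'\geq r$ be its rank. We may assume that $E'$ is
locally free. Since $E/E'(1)$ is generically generated by its sections, we have
$\det E'=\OO(e')$ with $0\leq e'\leq e-r'$. Outside a subset of codimension two,
$r'-1$ general sections of $E'$ span a trivial subbundle with quotient $\OO(e')$.
Hence
$$\hh^0(E(-1))=\hh^0(E')\leq r'-1+\binom{e-r'+N+1}{N+1}.$$
The right-hand side is a nonincreasing function of $r'$ for $1\leq r'\leq e$.
\qed

\section{Proof of Proposition~\ref{rankone}}\label{proofrankone}

\subsection{Construction of $L$}
We use the argument of the Grauert--M\"ulich theorem \cite[\S3.1]{HL}. Let $L_C$
be the saturation of the given subsheaf of $V_C$. By
Proposition~\ref{normal}(2), every subsheaf of $V_C/L_C$ has reduced degree less
than $(d+c-1)/2$. It follows that $L_C$ is the maximal destabilizing subsheaf of
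$V_C$, and that
\begin{equation}\label{gap}
{\rm Hom}\bigl(L_C(-1),\,V_C/L_C\bigr)=0 .
\end{equation}

Put $S=\HH^0(Y,\OO(1))$. Let $\mathbf G$ be the Grassmannian of subspaces
$P\subset S$ of dimension $N-1$, and let $C_P\subset X$ be the zero locus of $P$.
The incidence variety $I=\{(P,p)\ |\ p\in C_P\}$ is a Grassmann bundle over $X$.
Over a dense open subset of $\mathbf G$, the $L_{C_P}$ form a line subbundle of
the pullback of $V$ to $I$, by the existence of relative Harder--Narasimhan
filtrations \cite[Theorem 2.3.2]{HL}.

The derivative of this subbundle along the fibres of $I\to X$ restricts on
$C=C_P$ to a homomorphism
$$T_{I/X}|_C\to{\mathcal Hom}(L_C,V_C/L_C).$$
Now $T_{I/X}|_C=P^\vee\otimes\ker\bigl((S/P)\otimes\OO_C\to\OO_C(1)\bigr)$. By the
Koszul complex, this bundle is a quotient of a sum of copies of $\OO_C(-1)$. So
the derivative vanishes by~\eqref{gap}. The fibres of $I\to X$ are irreducible,
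hence the line $(L_{C_P})_p\subset V_p$ does not depend on the general $P$ with
$p\in C_P$.

These lines define a saturated subsheaf $L\subset V$ of rank one. It is a
subbundle outside a subset of codimension two, and it restricts to $L_C$ on $C$.
This proves assertion 1.

\subsection{A subfamily moving in the direction of $L$}
Assume now the hypotheses of assertion 2. Put
$$T_0=\{v\in T\ |\ s_v\in\HH^0(L)\}.$$
By Proposition~\ref{normal}(1), $T/T_0$ embeds in $\HH^0(Q(-1))$, so
$\dim T_0\geq\dim T-q$. In particular $T_0\neq0$. Since $T_0$ injects into
$\HH^0(\OO_X(d))$, the map $L\to\OO(d)$ is nonzero. It is therefore an isomorphism
at a general point.

Choose $q$ general points $p_1,\dots,p_q$ of $X$, and put
$$T_1=\{v\in T\ |\ s_v(p_1)=\dots=s_v(p_q)=0\}.$$
No nonzero section of $Q(-1)$ vanishes at $q$ general points. Hence
$T_1\subset T_0$. Viewed in $\HH^0(\OO_X(d))$, the space $T_1$ consists of the
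elements of $T_0$ that vanish at the $p_i$. Thus
$$\dim T_1\geq\dim T-2q>d^2\delta+1 .$$

Let $\X_b\to Z_b$ be the restriction of the family, and let $\X_b^q$ be its $q$-th
fibre power over $Z_b$. Consider the rational map
$$\X_b^q\dashrightarrow(Y\times R)^q,\qquad
(z',x_1,\dots,x_q)\mapsto\bigl(x_i,\rho(z',x_i)\bigr)_{1\leq i\leq q}.$$
Let $Z_1$ be the component of the fibre through the general point
$(z,p_1,\dots,p_q)$. The $x_i$ are constant on $Z_1$, so we may regard $Z_1$ as a
subvariety of $Z_b$. The point $z$ is a smooth and general point of $Z_1$, and
$T_zZ_1=T_1$ by~\eqref{zero}.

\begin{lemma}\label{fixed}
The linear systems $T_0$ and $T_1$ on $X$ have the same fixed divisor.
\end{lemma}

\begin{proof}
We impose the points one at a time. Let $U\subset\HH^0(\OO_X(d))$ be a subspace of
dimension greater than $d^2\delta+1$, and let $\phi$ be the rational map it
defines. The image of $\phi$ has dimension at least two. Otherwise it would be a
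nondegenerate curve in $\PP^{\dim U-1}$ dominated by $C$, of degree at most
$d^2\delta<\dim U-1$, which is impossible.

Let $p$ be a general point, and remove the fixed divisor of $U$. The base locus of
the sections vanishing at $p$ is then the union of the indeterminacy locus of
$\phi$ and the fibre of $\phi$ through $p$. Both have codimension at least two.
\end{proof}

Let $\Delta$ be this common fixed divisor, and put $A=\OO_X(d)(-\Delta)$. Then
$$\dim T\leq q+\dim T_0\leq q+\hh^0(A),$$
and $T_1$ generates $A$ outside a subset of codimension two. It remains to prove
that $\rdeg A_C\leq d/2$.

\subsection{A generically finite cover of $Y$}
Let $\X_1\to Z_1$ be the restricted family. Let $W\subset Y\times R$ be the closure
of the image of the rational map
$$\X_1\dashrightarrow Y\times R,\qquad(z',x)\mapsto(x,\rho(z',x)).$$
At a general point $(z,p)$, the image of the differential contains the tangent
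space to the graph of $\rho_z$. Modulo that space it is
$\{s_v(p)\ |\ v\in T_1\}=L_p$. Moreover $L_p$ maps isomorphically onto the normal
space of $X$ in $Y$. Therefore $\dim W=N+1$, and the projection $W\to Y$ is
dominant and generically finite. Let $\nu$ be its degree.

If $\nu=1$, then $W$ is the graph of a rational map $Y\dashrightarrow R$ which
restricts to $\rho_z$ on $X$. We have excluded this, so $\nu\geq2$.

Let $\widetilde W$ be a desingularization of $W$. The degree of $A_C$ does not
depend on the linear section, so we may choose $\Sigma$ general with respect to all
the preceding data. By Bertini's theorems, the preimage $\Sigma'$ of $\Sigma$ in
$\widetilde W$ is a smooth irreducible surface. Let $h$ be the pullback of $\OO(1)$
to $\Sigma'$, so that $h^2=\nu\delta$.

The rational map $\X_1\dashrightarrow\widetilde W$ is defined outside a subset of
codimension two, hence along $C$. For $z'\in Z_1$ near $z$, it maps the curve
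$X_{z'}\cap\Sigma$ isomorphically onto a smooth curve of $\Sigma'$. Let $C'$ be the
image of $C$. The restriction map $T_1\to\HH^0(\OO_C(d))$ thus factors as
$$T_1\to\HH^0(N_{C'/\Sigma'})\to\HH^0(N_{C/\Sigma})=\HH^0(\OO_C(d)).$$
The subsheaf of $\OO_C(d)$ generated by $T_1$ is $A_C$. It is contained in the
image of $N_{C'/\Sigma'}$, so $\deg A_C\leq(C')^2$. Since $C'\cdot h=d\delta$, the
Hodge index theorem on $\Sigma'$ gives
$$\deg A_C\ \leq\ (C')^2\ \leq\ \frac{(C'\cdot h)^2}{h^2}=\frac{d^2\delta}{\nu}.$$
Hence $\rdeg A_C\leq d/\nu\leq d/2$. \qed

\end{document}
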